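\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\slk}{\mathrm{sl}}
\newcommand{\tb}{\mathrm{tb}}
\newcommand{\rot}{\mathrm{rot}}

\theoremstyle{plain}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\sc Definition}
\newtheorem{example}[theorem]{\sc Example}
\newtheorem{question}[theorem]{\sc Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}

\title[Infinitude of non-destabilizable knots]{On the Infinitude of non-destabilizable Legendrian and transverse knots via Cyclic Covers}
\author{Claude}
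\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every Legendrian or transverse knot in the standard contact $3$-sphere is an iterated stabilization of a knot that does not destabilize. We show that a single knot type, which can be chosen hyperbolic, may contain infinitely many non-destabilizable transverse knots, and hence infinitely many non-destabilizable Legendrian knots. Such a knot type has arbitrarily large grid diagrams and closed braids that cannot be simplified monotonically. Our examples differ by Dehn twists along a Heegaard torus. As in the work of Bowden and Colin on Anosov flows, we study them on infinite cyclic covers, where the twists change the asymptotic slope. From these covers we build tight branched covers of infinite degree, which obstruct destabilization.
\end{abstract}

\maketitle

\section{Introduction}

Call a Legendrian or transverse knot in $(S^3,\xi_{st})$ a {\it peak} if it is not the stabilization of another one. Our main result is:

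\begin{theorem}[Infinitely many peaks: Transverse Case]\label{thm:transverse}
There is a hyperbolic knot type $\mathcal K$ containing transverse peaks $K_0,K_1,K_2,\dots$ with self-linking numbers $\slk(K_n)=\slk(K_0)-2n$.
\end{theorem}

The Legendrian statement is a formal consequence.

\begin{theorem}[Infinitely many peaks: Legendrian Case]\label{thm:legendrian}
The knot type $\mathcal K$ contains infinitely many Legendrian peaks, with Thurston-Bennequin invariants tending to $-\infty$.
\end{theorem}

By Bennequin's inequality \cite{Be}, every Legendrian or transverse knot destabilizes to a peak. One therefore classifies the representatives of a knot type by listing its peaks and deciding when their stabilizations agree. A basic open question has been whether this list is always finite. The theorems above answer it in the negative. They also show that the classical invariants need not classify once they are negative enough: for every $n\geq1$, the knot $K_n$ is not isotopic to the $n$-fold stabilization of $K_0$.

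The list of peaks is finite for the unknot \cite{EF}, for torus knots and the figure-eight knot \cite{EH1}, and for twist knots \cite{ENV}. In these cases all Legendrian peaks have maximal Thurston-Bennequin invariant. The first peak below the maximum was found by Etnyre-Honda \cite{EH2}, and others appear in \cite{SV,CN}. The closest result to ours that we know of is due to Etnyre-LaFountain-Tosun \cite{ELT}. Among cables of positive torus knots they found Legendrian and transverse peaks arbitrarily far below the maximum. There the knot type has to change with the depth, and each type has finitely many peaks. In the other direction, Colin-Giroux-Honda \cite{CGH} proved that a knot type has finitely many Legendrian representatives with a given Thurston-Bennequin invariant.

The question also has a combinatorial side. Any closed braid or grid diagram of the unknot can be made trivial by exchange moves and destabilizations, by Birman-Menasco \cite{BM} and Dynnikov \cite{Dy}. For a general knot type one might hope that this process always reaches a finite set of terminal diagrams. It does not:

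\begin{corollary}\label{cor:diagrams}
The knot type $\mathcal K$ has closed braid representatives of arbitrarily large braid index, and grid diagrams of arbitrarily large size, that admit no destabilization after any sequence of exchange moves.
\end{corollary}

\subsection{Outline of Proof}

A cover of $S^3$ that branches along a stabilized transverse knot is overtwisted. It is thus enough to find one tight branched cover for each $K_n$, and we are free to use covers of infinite degree.

We begin with links. There is a transverse link $J$ with four components whose double branched cover $Y$ is a nilmanifold. A Heegaard torus of $S^3$ splits $J$ into two pairs and lifts to incompressible tori in $Y$. Twisting a fifth component $L_0$ along this torus gives transverse links $J\cup L_n$ of one smooth type. Let $\gamma_n\in\pi_1(Y)$ be the class of a lift of $L_n$. We identify the cyclic cover $Y^{\gamma_n}$ with the space of $1$-jets on a circle and compute its asymptotic slope. This computation has two consequences. The slope drops by $2$ with each twist, and so does the self-linking number. Moreover the lift of $L_n$ is the push-off of a Legendrian core that attains this slope, so the double cover of $Y^{\gamma_n}$ branched along it is tight.

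Next we join the five components into one without losing tightness. To join two components we need a bijection between the branch points lying over them, and covers of infinite degree always provide one. A last twisting operation, which does not change the cover, makes the knot hyperbolic.

\subsection*{Relation to other work}
The idea of testing a loop $\gamma$ by the contact structure on the cover $\widetilde Y/\langle\gamma\rangle$ and its slope at infinity is taken from Bowden-Colin \cite{BC}, who use it to prove that a closed hyperbolic $3$-manifold carries finitely many Anosov flows. Proposition \ref{prop:slope} is modelled on their computation for an annulus made of Reeb components. Dehn twists along tori are the ambiguity in the finiteness theorem of \cite{CGH} that keeps their argument from extending to toroidal manifolds, and here they are the source of our examples. The use of covers to bound the twisting of curves in circle bundles goes back to Kanda \cite{Ka} and Giroux \cite{Gi}. Overtwistedness of covers branched along stabilized knots is due to Plamenevskaya \cite{Pl}. The move in Lemma \ref{lem:twist} is the one Montesinos used to connect branch sets \cite{Mo}. For finite covers, both of these appear in the contact setting in the work of Casey \cite{Ca} and Casals-Etnyre \cite{CE}.

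\section{Contact knot theory in Dimension 3}

We refer to \cite{Et,Ge} for the material of this section. Contact structures are cooriented, and transverse links are oriented by the coorientation.

\subsection{Braids and stabilization}\label{sub:braids}
Write $\xi_{st}=\ker(r_1^2d\varphi_1+r_2^2d\varphi_2)$ on $S^3\subset\mathbb C^2$. The complement of the axis $\{r_2=0\}$ is contactomorphic to
\begin{equation}\label{eq:axis}
\big(\R^2\times\R/2\pi\Z,\ \ker(dz+x\,dy-y\,dx)\big),
\end{equation}
and the levels of $z$ are the pages of an open book supporting $\xi_{st}$. Every transverse link is transversely isotopic to a closed braid about this axis \cite{Be}. Let $\sigma$ be the generator of the braid group on two strands. We write $U$ for the closure of the trivial $1$-braid and $U^-$ for the closure of $\sigma^{-1}$. The {\it stabilization} of a transverse knot $K$ is the connected sum $K\#U^-$, or equivalently the result of a negative Markov move.

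A Legendrian knot has a positive transverse push-off, with $\slk=\tb-\rot$, and every transverse knot arises in this way. The push-off of the unknot with $\tb=-1$ is $U$. One of the two Legendrian stabilizations leaves the push-off unchanged and the other stabilizes it. For a knot of genus $g$, Bennequin's inequality reads $\tb+|\rot|\leq 2g-1$.

\subsection{Boxes}\label{sub:boxes}
Let $\Lambda$ be a transverse link. An {\it arc on $\Lambda$} is an embedded arc $e$ meeting $\Lambda$ exactly in its endpoints. Make $e$ Legendrian by a $C^0$-small isotopy, and take a contact form whose Reeb field is tangent to $\Lambda$. A flow box for this field gives coordinates near $e$ in which
$$\xi_{st}=\ker(dz+x\,dy-y\,dx),\qquad e=\{|x|\leq1,\ y=z=0\},\qquad \Lambda=\{x=\pm1,\ y=0\}.$$
A {\it box} around $e$ is a set $Q=D\times[-\delta,\delta]$ in this chart, where $D$ is a thin convex disk containing $e$ in its interior and $\delta$ is small.

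Any $2$-braid can be drawn in $Q$ as two graphs $z\mapsto(x(z),y(z))$ that agree with $\Lambda$ near $z=\pm\delta$. These graphs become transverse when $y$ is multiplied by a small constant. We refer to the replacement of $\Lambda\cap Q$ by them as {\it inserting the braid along $e$}.

\subsection{Three classical results}
A {\it surgery of index one} removes two Darboux balls from a contact manifold, connected or not, and glues in the complement of two Darboux balls in $(S^3,\xi_{st})$. We call a closed contact manifold Stein fillable if it bounds a possibly disconnected Stein domain.

\begin{theorem}[Eliashberg, Gromov, Weinstein; see \cite{Ge}]\label{thm:fillable}
Closed Stein fillable contact $3$-manifolds are tight, and they remain Stein fillable after a surgery of index one.
\end{theorem}

\begin{theorem}[Eliashberg \cite{El}]\label{thm:ball}
Two tight contact structures on a $3$-ball that agree near the boundary are isotopic relative to the boundary.
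\end{theorem}

If a contact structure is invariant under a free circle action, its {\it dividing set} is the multicurve in the quotient surface over which the orbits are Legendrian.

\begin{theorem}[Lutz \cite{Lu}]\label{thm:lutz}
Consider two invariant contact structures on principal circle bundles over $S^2$, each with a single circle as dividing set. If the bundles have the same Euler number for the contact orientations, the structures are contactomorphic.
\end{theorem}

\section{Transverse Links and branched covers}

\subsection{Covers of infinite degree}
Let $\Lambda$ be a transverse link. Consider a covering of $S^3\setminus\Lambda$ with finitely or countably many sheets, not necessarily connected, in which each meridian permutes the sheets by a product of disjoint transpositions. Near $\Lambda$ there are coordinates with $\xi_{st}=\ker(dz+r^2d\varphi)$. On two sheets exchanged by a meridian we set $\hat\varphi=\varphi/2$ and $\hat r=\sqrt2\,r$. The form becomes $dz+\hat r^2d\hat\varphi$, which extends over $\hat r=0$. On a fixed sheet we fill in $r=0$ in the obvious way. This gives a contact manifold $W$ and a map $f\colon W\to S^3$, which we call a {\it cover branched along $\Lambda$}.

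For finite covers this is the construction of Gonzalo \cite{Go}, up to a change of radial coordinate. The result does not depend on the coordinates, and if $\Lambda$ is a closed braid it is supported by the lifted open book, see \cite{Pl,CE}. Independence of the coordinates is proved by Gray's argument in a tubular neighbourhood of $\Lambda$. It holds in infinite degree as well. Indeed, each component of the preimage of this neighbourhood is a quotient of one of two models $\R\times D^2$, of local degree $1$ or $2$, and on these the argument is equivariant under a cocompact deck group.

\begin{example}\label{ex:covers}
The lifted open books identify the following covers.
\begin{itemize}
\item[(i)] The double cover branched along $U$ has disk pages, so it is $(S^3,\xi_{st})$.
\item[(ii)] The double cover branched along $U^-$ has annular pages and its monodromy is a negative Dehn twist, so it is overtwisted.
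\item[(iii)] The braid $\sigma$ acts on the monodromies of the two meridians by $(a,b)\mapsto(aba^{-1},a)$, and $\sigma^3$ fixes the pair $((12),(23))$. This pair thus defines a $3$-fold cover branched along the closure of $\sigma^{3j}$, for any $j\geq0$. Its pages are connected of Euler characteristic $3-2=1$, so it is $(S^3,\xi_{st})$.
\end{itemize}
\end{example}

\subsection{Good covers}

\begin{definition}\label{def:good}
A cover $W$ branched along $\Lambda$ is {\it good} if
\begin{itemize}
\item[(a)] the monodromy of every meridian contains infinitely many transpositions;
\item[(b)] every compact subset of $W$ has a neighbourhood that contact embeds in a closed Stein fillable manifold.
\end{itemize}
\end{definition}

An overtwisted disk is compact, so good covers are tight by Theorem \ref{thm:fillable}.

\begin{lemma}[cf.\ \cite{Pl}]\label{lem:peak}
A transverse knot with a good cover is a peak.
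\end{lemma}
\begin{proof}
Suppose that $K=K'\#U^-$. Then $(S^3,K)$ contains a copy of $(S^3\setminus B,U^-\setminus B)$, where $B$ is a small standard ball centred on $U^-$. This is a ball with an unknotted arc, so the fundamental group of the complement of the arc is generated by a meridian. By (a), a good cover contains the double cover of this ball branched along the arc. That double cover is the manifold of Example \ref{ex:covers}(ii) with a Darboux ball removed. It is overtwisted, because a Darboux ball can be shrunk and moved off an overtwisted disk. This contradicts (b).
\end{proof}

\section{Slopes of cyclic covers}

\subsection{$\Z$-covers}
Let $(Y,\xi)$ be universally tight and let $\gamma\in\pi_1(Y)$ be such that $Y^\gamma=\widetilde Y/\langle\gamma\rangle$ is an open solid torus. In \cite{BC} the {\it asymptotic slope} of $\gamma$ is defined as the limit of the slopes of the dividing curves for an exhaustion of $Y^\gamma$ by concentric solid tori with convex boundary. We only need the following case.

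\begin{example}[Jet spaces]
For $k\geq1$ let
$$\mathcal J_k=\big((\R/2\pi k\Z)_q\times\R^2_{(p,z)},\ \ker(dz-p\,dq)\big).$$
The tori $\{p^2+z^2=R^2\}$ are transverse to the contact vector field $p\partial_p+z\partial_z$, and their dividing set is $\{z=0\}$. The asymptotic slope is therefore the product framing, which is the contact framing of the Legendrian zero section. We call a transverse curve of the form
$$C=\{z=0,\ p=-g(q)\},\qquad g>0,$$
an {\it extremal core} of $\mathcal J_k$. It is a positive push-off of the zero section.
\end{example}

\begin{lemma}\label{lem:core}
If $C$ is an extremal core, there is a double cover of $\mathcal J_k$ branched along $C$ in which every compact set has a neighbourhood that contact embeds in $(S^3,\xi_{st})$.
\end{lemma}
\begin{proof}
Identify a neighbourhood of the zero section with a neighbourhood of the Legendrian unknot with $\tb=-1$. Let $R>\max g$. For small $\varepsilon$, the contactomorphism $(q,p,z)\mapsto(q,\varepsilon p,\varepsilon z)$ embeds the tube $\{p^2+z^2<R^2\}$ in this neighbourhood, and it takes $C$ to a copy of $U$. Pull back the cover of Example \ref{ex:covers}(i). The embeddings for different $R$ and $\varepsilon$ are isotopic where both are defined. Hence all these pull-backs are restrictions of one double cover of $\mathcal J_k$, and they exhaust it.
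\end{proof}

\subsection{A nilmanifold over $S^3$}
Let $c=\pm1/\pi$, the sign to be fixed in Lemma \ref{lem:sphere}. On $\R^3$ consider
$$\eta=d\theta+cy\,dx,\qquad \alpha=\cos x\ \eta+\sin x\ dy.$$
Put
\begin{equation}\label{eq:jet}
q=x,\qquad p=-\theta\sin x+(1-c)\,y\cos x,\qquad z=\theta\cos x+y\sin x .
\end{equation}
Then $\alpha=dz-p\,dq$. For fixed $x$ the map $(y,\theta)\mapsto(p,z)$ is linear, of determinant $1-c\cos^2x>0$. So $(q,p,z)$ are global coordinates, and for either sign of $c$ the form $\alpha$ is a contact form inducing the orientation $dx\wedge dy\wedge d\theta$.

Both $\eta$ and $\alpha$ are preserved by the maps that send $(x,y,\theta)$ to
$$(x+2\pi,y,\theta),\qquad (x,y+2\pi,\theta-2\pi cx),\qquad (x,y,\theta+2\pi).$$
The quotient $Y$ by the group they generate is a principal circle bundle over $T^2=(\R/2\pi\Z)^2$ with connection $\eta$. Its Euler number is $\pm2$, and changes sign with $c$. The involution
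$$\iota(x,y,\theta)=(-x,-y,\theta)$$
preserves $\alpha$, descends to $Y$ and commutes with the circle action. It fixes pointwise the four fibres over $(\pi\Z/2\pi\Z)^2$. Over $(\pi,\pi)$ this holds because $2\pi^2c\in2\pi\Z$.

\begin{lemma}\label{lem:sphere}
For one sign of $c$, the map $Y\to Y/\iota$ is a double cover of $(S^3,\xi_{st})$ branched along a transverse link $J$ with four components.
\end{lemma}
\begin{proof}
The fixed fibres are transverse. Near each of them, trivialize the bundle so that $\iota$ acts only on the base. The contact structure is then $\ker(d\theta+\beta)$, with $\beta$ an $\iota$-invariant primitive of an area form. The equivariant Darboux theorem and a change of trivialization give $\beta=\hat r^2d\hat\varphi$, with $\iota$ acting by $\hat\varphi\mapsto\hat\varphi+\pi$. The coordinates $r=\hat r/\sqrt2$ and $\varphi=2\hat\varphi$ make $Y/\iota$ a contact manifold of which $Y$ is a double branched cover.

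The circle action descends to a free contact action on $Y/\iota$. The base is the sphere $T^2/\pm$ and the Euler number is half that of $Y$. The dividing set is the image of $\{\cos x=0\}$, a single circle. On the other hand, the free action $(z_1,z_2)\mapsto(e^{it}z_1,e^{-it}z_2)$ preserves $(S^3,\xi_{st})$, has Euler number $\pm1$, and its dividing set is the circle $\{r_1=r_2\}$. Choose the sign of $c$ so that the Euler numbers agree, and apply Theorem \ref{thm:lutz}.
\end{proof}

From now on we identify $Y/\iota$ with $(S^3,\xi_{st})$.

\subsection{The twisted links}
Let $A\subset T^2/\pm$ be the annulus $\{\pi/3\leq y\leq2\pi/3\}$, and let $\widehat A\subset S^3$ be the thickened torus over it. The closure of $S^3\setminus\widehat A$ consists of two solid tori $V_1$ and $V_2$, each containing two components of $J$.

Take a smooth odd non-decreasing function $\chi$ that vanishes near $[-\pi/3,\pi/3]$ and satisfies $\chi(y+\pi)=\chi(y)+2\pi$. The map $(x,y)\mapsto(x+\chi(y),y)$ descends to a Dehn twist $\tau$ of $T^2/\pm$ supported in the interior of $A$. The line $\{x=\pi/2+y\}$ projects to a simple closed curve $\ell_0$ that misses the four branch points and crosses $A$ twice. The curve $\ell_n=\tau^n(\ell_0)$ is the projection of
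\begin{equation}\label{eq:line}
\{x=\pi/2+y+n\chi(y)\}.
\end{equation}
This is a graph $y=\psi_n(x)$ with $\psi_n'>0$. Its stabilizer is generated by the translation by $(2\pi(2n+1),2\pi)$.

\begin{lemma}\label{lem:links}
There are transverse knots $L_n\subset S^3\setminus J$, for $n\geq0$, with the following properties.
\begin{itemize}
\item[(i)] $L_n$ has a lift to $\R^3$ that is a graph over the $x$-axis, oriented by $x$. Its stabilizer is generated by an element $\gamma_n\in\pi_1(Y)$ that increases $x$ by $2\pi(2n+1)$.
\item[(ii)] $L_n=h_n(L_0)$ for a diffeomorphism $h_n$ of $S^3$ that commutes with the circle action and is supported in the interior of $\widehat A$.
\item[(iii)] $L_0\cap\widehat A$ consists of two arcs transverse to the levels of $y$.
\end{itemize}
\end{lemma}
\begin{proof}
Near each point where $\sin x=-1$, change $\psi_n$ by a $C^0$-small periodic perturbation so that $\psi_n'<0$ at that point. This moves $\ell_n$ by an isotopy supported in small disks that miss $\partial A$. We use the same perturbation outside $A$ for all $n$. For $n=0$ none is needed inside $A$. We now have
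\begin{equation}\label{eq:sign}
\psi_n'(x)\sin x>0\quad\text{whenever}\quad\cos x=0 .
\end{equation}
A lift $x\mapsto(x,\psi_n(x),\theta(x))$ is positively transverse exactly when $w=\theta'+c\psi_n$ satisfies
\begin{equation}\label{eq:transverse}
w\cos x+\psi_n'\sin x>0 .
\end{equation}
This condition on $w$ is open and convex, and by \eqref{eq:sign} it can be met at each point. So solutions exist, with prescribed germs at the ends of an interval if desired. A solution remains one if we increase $w$ where $\cos x>0$ or decrease it where $\cos x<0$. On an interval where $\cos x$ takes both signs we can therefore also prescribe $\int w\,dx$, and with it the total variation of $\theta$.

For $n=0$, take a $2\pi$-periodic solution whose integral makes the lift close up in $Y$ after one period. This defines $L_0$, and (iii) holds.

For $n\geq1$, lift $\tau^n$, followed by the small isotopy in $A$, to a bundle diffeomorphism supported in the interior of $\widehat A$. It takes $L_0$ to a section over $\ell_n$ that agrees with $L_0$ near $V_1\cup V_2$. Along each of the two arcs of $\ell_n\cap A$, the coordinate $x$ increases by more than $2\pi$. Over each arc we can thus replace the section by a transverse one with the same germs at the ends and the same total variation of $\theta$. Call the result $L_n$. The old and new sections differ by a real function with compact support in the two open arcs. Extend it to a function with compact support in the interior of $A$, and rotate the fibres by this function. Composing with the previous diffeomorphism gives $h_n$. Property (i) follows from \eqref{eq:line}.
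\end{proof}

We set $\Lambda_n=J\cup L_n$. These links coincide near $V_1\cup V_2$.

\subsection{Computing the slopes}
The vector field $X=\partial_x-cy\,\partial_\theta$ is a nowhere vanishing section of $\ker\alpha$ on $Y$, and $\iota_*X=-X$. Both $X$ and $\partial_\theta$ define framings of $L_n$, and hence longitudes of $Y^{\gamma_n}$.

\begin{proposition}\label{prop:slope}
There is a contactomorphism $Y^{\gamma_n}\cong\mathcal J_{2n+1}$ that takes the closed curve covered by the lift in Lemma \ref{lem:links}(i) to an extremal core. The asymptotic slope of $\gamma_n$ is the framing $X$, and it makes $-(2n+1)$ turns with respect to the framing $\partial_\theta$.
\end{proposition}
\begin{proof}
Put $k=2n+1$ and use the coordinates \eqref{eq:jet}. The deck transformation $\gamma_n$ preserves $dz-p\,dq$ and adds $2\pi k$ to $q$. Hence $d(z\circ\gamma_n-z)=(p\circ\gamma_n-p)\,dq$, and so
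$$\gamma_n(q,p,z)=(q+2\pi k,\ p+G'(q),\ z+G(q))$$
for some function $G$. Along the lift of $L_n$ we have $z=H(q)$ for some function $H$, and invariance gives $H(q+2\pi k)=H(q)+G(q)$. Replace $z$ by $z-H(q)$ and $p$ by $p-H'(q)$. The contact form is unchanged and $\gamma_n$ becomes a translation in $q$. The lift becomes a graph contained in $\{z=0\}$, and it has $p<0$ because it is positively transverse. This proves the first assertion.

The sections of $\ker\alpha$ on which $dq=1$ form a convex set. It contains $X$ and $\partial_q+p\partial_z$, so these define the same framing. Modulo the tangent vector $\partial_q-g'\partial_p$ of the extremal core, the second one equals $g'\partial_p-g\partial_z$. As $g>0$, this is the product framing. Finally, by \eqref{eq:jet},
$$\partial_\theta=\cos q\ \partial_z-\sin q\ \partial_p .$$
For the contact orientation $dq\wedge dp\wedge dz$, this vector makes $k$ positive turns with respect to the product framing.
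\end{proof}

The change of slope is seen downstairs as a change of self-linking number.

\begin{corollary}\label{cor:sl}
Let $K_n$ be transverse knots obtained from the links $\Lambda_n$ by one and the same modification in the interior of $V_1\cup V_2$. Then the $K_n$ have the same oriented knot type, and $\slk(K_n)=\slk(K_0)-2n$.
\end{corollary}
\begin{proof}
We have $K_n=h_n(K_0)$ and $h_n$ preserves the orientation of $S^3$, which gives the first claim. Take a framing of $K_0$ equal to $\partial_\theta$ in $\widehat A$. Its image under $h_n$ is a framing of $K_n$ with the same linking number. It is again equal to $\partial_\theta$ in $\widehat A$, and it is unchanged elsewhere.

Let $s$ be a nowhere vanishing section of $\xi_{st}$. Choose a sign for $X$ on $\widehat A$. For two normal fields $a,b$ write $t_n(a,b)$ for the total number of turns of $a$ with respect to $b$ along $L_n\cap\widehat A$. Since $\slk$ is the linking number of the framing $s$,
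$$\slk(K_n)-\slk(K_0)=\big(t_n(s,X)-t_0(s,X)\big)+\big(t_n(X,\partial_\theta)-t_0(X,\partial_\theta)\big).$$
The second term is $-2n$ by Proposition \ref{prop:slope}, because $L_n=L_0$ outside $\widehat A$. The first is the degree of the angle function $\widehat A\to S^1$ between $X$ and $s$ on the cycle $h_n(L_0\cap\widehat A)-(L_0\cap\widehat A)$. As $h_n$ fixes $\partial\widehat A$, the homology class of this cycle in $\widehat A$ depends only on $[L_0\cap\widehat A]\in H_1(\widehat A,\partial\widehat A)\cong\Z$, and does so linearly. The two arcs cross $\widehat A$ in opposite directions, so this class is zero and the first term vanishes.
\end{proof}

\section{Detecting Peaks via Branched Covers}

This section proves Theorem \ref{thm:transverse} except for hyperbolicity. We will keep track of certain arcs, along which a link can be twisted at no cost.

\begin{definition}
Let $W$ be a cover branched along $\Lambda$ and $e$ an arc on $\Lambda$. The meridians at the two ends of $e$, joined along $e$ to an interior base point, act on the sheets by two permutations. We say that $e$ is {\it admissible} for $W$ if every orbit of the group they generate has one or three elements.
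\end{definition}

On an orbit with three elements the two meridians act as distinct transpositions. Admissibility is unchanged by a homotopy of $e$ in the exterior of $\Lambda$.

\begin{theorem}\label{thm:knots}
There are transverse knots $K_n'$, obtained from the links $\Lambda_n$ by one and the same modification in the interior of $V_1\cup V_2$, that have good covers $W_n$. For $i=1,2$ there is an arc in the interior of $V_i$ that is admissible for every $W_n$.
\end{theorem}

\subsection{The Link Case}

\begin{lemma}\label{lem:linkcover}
Each link $\Lambda_n$ has a good cover.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:slope}, Lemma \ref{lem:core} gives a double cover $W\to Y^{\gamma_n}$ branched along a closed lift of $L_n$. The composition
$$W\longrightarrow Y^{\gamma_n}\longrightarrow Y\longrightarrow S^3$$
has local degree at most $2$, because $L_n$ misses $J$. It is a cover branched along $\Lambda_n$ that satisfies (b), and every meridian acts non-trivially. The disjoint union of countably many copies of $W$ satisfies both (a) and (b).
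\end{proof}

\subsection{Twisting along admissible arcs}

\begin{lemma}\label{lem:twist}
Let $f\colon W\to S^3$ be a good cover branched along $\Lambda$, and let $Q$ be a box around an admissible arc. Let $\Lambda'$ be obtained by inserting $\sigma^{3j}$ in $Q$, with $j\geq 1$. Then $\Lambda'$ has a good cover $W'$ that agrees with $W$ outside the interior of $Q$.
\end{lemma}
\begin{proof}
Every component of $f^{-1}(Q)$ has degree $1$ or $3$. We keep those of degree $1$. View $Q$ as a subset of \eqref{eq:axis}, and close up the old and the new braid with vertical segments. A component of degree $3$ is then the part lying over $Q$ of the cover in Example \ref{ex:covers}(iii) for the trivial braid. Replace it by the part lying over $Q$ of the cover for $\sigma^{3j}$. The two covers have the same monodromy near $\partial Q$, so this defines a cover $W'$ branched along $\Lambda'$.

The old piece and the new one fibre over $[-\delta,\delta]$ with disk fibres, so both are balls. Both are tight, being subsets of $(S^3,\xi_{st})$. They agree near the boundary, if we use the same coordinates along $\Lambda$ and $\Lambda'$ there. By Theorem \ref{thm:ball} they are contactomorphic relative to the boundary. The pieces are disjoint and form a locally finite family, so $W'$ is contactomorphic to $W$ and satisfies (b). It satisfies (a) because every component of $\Lambda'$ has a meridian outside $Q$.
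\end{proof}

\subsection{Joining two components}
Let $e$ be an arc on $\Lambda$ whose ends lie on different components. We define the {\it joining} of $\Lambda$ along $e$, an operation that takes place in a small neighbourhood of $e$ and does not refer to any cover.

Take a ball $E$, disjoint from $\Lambda$, around a middle segment of $e$. Inside $E$ take three disjoint Darboux balls $B_1,B_2,B_3$. In $B_m$ place a copy $U_m$ of $U$, bounding a disk $D_m\subset B_m$. Choose four disjoint arcs on $\Lambda\cup U_1\cup U_2\cup U_3$, whose interiors miss the disks $D_m$, as follows:
\begin{itemize}
\item $e_0$ follows $e$ from its first endpoint to $E$, and continues inside $E$ to $U_1$;
\item $e_1$ joins $U_1$ to $U_2$, and $e_2$ joins $U_2$ to $U_3$, both inside $E$;
\item $e_3$ starts on $U_3$, runs inside $E$, and then follows $e$ to its second endpoint.
\end{itemize}
Insert $\sigma^3$ along each of them, using disjoint boxes. Each insertion merges two distinct components, so the new link has one component fewer than $\Lambda$. Let $e^*$ be the straight arc between the two strands in the bottom face of the box around $e_0$.

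\begin{lemma}\label{lem:join}
If $\Lambda$ has a good cover, then its joining along $e$ has a good cover for which $e^*$ is admissible.
\end{lemma}
\begin{proof}
The given cover is trivial over $E$, and we label its sheets there. By (a), the meridians at the two ends of $e$ act by permutations of the form
$$\mu_0=\prod_{i\in\N}(a_i\ a_i'),\qquad \mu_4=\prod_{i\in\N}(b_i\ b_i').$$
In each product the transpositions are disjoint, but the two supports may overlap in any way. Add to the cover new unbranched copies of $(S^3,\xi_{st})$, labelled $u_i$ and $v_i$ for $i\in\N$. The cover is still good. Put
$$\mu_1=\prod_{i\in\N}(a_i\ u_i),\qquad \mu_2=\prod_{i\in\N}(u_i\ v_i),\qquad \mu_3=\prod_{i\in\N}(u_i\ b_i).$$
For $m=1,2,3$, cut the cover along the preimage of $D_m$ and reglue it by $\mu_m$. This gives a cover $W$ branched along $\Lambda\cup U_1\cup U_2\cup U_3$ that satisfies (a).

We check (b). For each transposition of $\mu_m$, two copies of $B_m$ have been replaced by the double cover of $B_m$ branched along $U_m$. By Example \ref{ex:covers}(i) this piece is $(S^3,\xi_{st})$ minus two Darboux balls. So $W$ is obtained from a good cover by a locally finite family of surgeries of index one. A compact subset of $W$ meets only finitely many of the new pieces. Take a compact subset of the old cover that contains the rest of it together with the corresponding balls, embed a neighbourhood in a closed Stein fillable manifold, and perform these finitely many surgeries there. The result is Stein fillable by Theorem \ref{thm:fillable}. Hence $W$ is good.

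The meridians at the ends of $e_m$ act by $\mu_m$ and $\mu_{m+1}$. For $m=0,1,2,3$, the non-trivial orbits of this pair are respectively the sets
$$\{a_i,a_i',u_i\},\qquad \{a_i,u_i,v_i\},\qquad \{u_i,v_i,b_i\},\qquad \{u_i,b_i,b_i'\}.$$
All four arcs are thus admissible, and we apply Lemma \ref{lem:twist} four times. The cover does not change near the boundaries of the boxes, so $e^*$ is admissible for the result.
\end{proof}

\begin{remark}
The proof indexes the transpositions of $\mu_0$ and of $\mu_4$ by the same set. This cannot be avoided, since the two meridians become conjugate. In the cover of Lemma \ref{lem:linkcover}, before taking copies, a meridian of $J$ moves every sheet while a meridian of $L_n$ moves only two. It is the infinite degree that lets us match them.
\end{remark}

\subsection*{Conclusion of proof of Theorem \ref{thm:knots}}
Each $V_i$ contains one arc of $L_n$ and two components of $J$, all independent of $n$. In the interior of each $V_i$ choose two disjoint arcs joining these two components to $L_n$. Let $K_n'$ be the result of joining $\Lambda_n$ along the four arcs, in disjoint neighbourhoods and with the same choices for all $n$. This is a knot, and it has a good cover by Lemmas \ref{lem:linkcover} and \ref{lem:join}. Outside its own neighbourhood, a joining changes the cover only by adding unbranched sheets. So the four arcs $e^*$ are still admissible at the end, and each $V_i$ contains two of them. \qed

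\section{Proof of main results}

\subsection{Transverse Peaks in a Hyperbolic Knot Type}
By Lemma \ref{lem:peak} and Corollary \ref{cor:sl}, the knots $K_n'$ are already infinitely many peaks of a single knot type. To make this type hyperbolic we use the following results. A compact connected orientable $3$-manifold with non-empty boundary is {\it excellent} if it is irreducible, boundary-irreducible, not a ball, and all its properly embedded incompressible annuli and tori are boundary parallel.

\begin{theorem}[Myers \cite{My}]\label{thm:myers}
\begin{itemize}
\item[(i)] In a compact connected orientable $3$-manifold with no boundary spheres, every properly embedded arc is homotopic, relative to its endpoints, to one with excellent exterior.
\item[(ii)] Let two excellent manifolds $X_1,X_2$ be glued along a compact connected surface $F\subset\partial X_i$ of negative Euler characteristic. If $F$ and its complement in $\partial X_i$ are incompressible in $X_i$ for $i=1,2$, then the union is excellent.
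\end{itemize}
\end{theorem}

\begin{theorem}[Thurston \cite{Th}, see also \cite{Mor}]\label{thm:thurston}
\begin{itemize}
\item[(i)] If $X$ is excellent and $P$ is a multicurve that cuts $\partial X$ into pairs of pants, then $X\setminus P$ has a complete hyperbolic metric of finite volume with totally geodesic boundary.
\item[(ii)] Filling some cusps of a hyperbolic $3$-manifold of finite volume gives a hyperbolic manifold, provided that finitely many slopes are avoided on each of them.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:transverse}]
Let $N_i$ be the exterior of the arc $K_0'\cap V_i$ in $V_i$. By Theorem \ref{thm:myers}(i), the admissible arc in $V_i$ given by Theorem \ref{thm:knots} is homotopic in $N_i$ to an arc $d_i$ with excellent exterior $X_i\subset N_i$. The arc $d_i$ is still admissible for every $W_n$.

By Lemma \ref{lem:links}(iii), the exterior of $K_0'\cap\widehat A$ in $\widehat A$ is a product $F\times[0,1]$, where $F$ is a torus with two holes. In $\partial X_i$, both $F$ and its complement are tori with two holes. They are $\pi_1$-injective in $\partial X_i$, hence incompressible in $X_i$. By Theorem \ref{thm:myers}(ii), the exterior $X'$ of the graph $K_0'\cup d_1\cup d_2$ is excellent.

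Choose a box $Q_i\subset V_i$ around $d_i$. Let $\Delta_i$ be its middle slice $\{z=0\}$ and put $C_i=\partial\Delta_i$. Cut the exterior of the link $K_0'\cup C_1\cup C_2$ along the two pairs of pants given by $\Delta_1$ and $\Delta_2$. The result is homeomorphic to $X'$. The boundary tori are cut into six annuli in $\partial X'$, whose complement consists of four pairs of pants. Apply Theorem \ref{thm:thurston}(i) to the cores of these annuli. The boundary becomes four totally geodesic thrice-punctured spheres, which can be glued back in pairs by isometries, as in \cite{Ad}. The resulting metric is complete, since each cusp section is a flat annulus whose two boundary circles have the same length. So $K_0'\cup C_1\cup C_2$ is a hyperbolic link.

Let $K_n$ be obtained from $K_n'$ by inserting $\sigma^{6j}$ in both $Q_1$ and $Q_2$. This amounts to $3j$ full twists along each disk $\Delta_i$. Hence the complement of $K_0$ is a Dehn filling of the above link complement along $C_1$ and $C_2$, with slopes that are different for different $j$. By Theorem \ref{thm:thurston}(ii) we can fix $j$ so that $K_0$ is hyperbolic.

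By Corollary \ref{cor:sl}, all the $K_n$ have the knot type $\mathcal K$ of $K_0$, and $\slk(K_n)=\slk(K_0)-2n$. Each $K_n$ has a good cover by Lemma \ref{lem:twist}, so it is a peak by Lemma \ref{lem:peak}.
\end{proof}

\subsection{Legendrian Peaks}

\begin{proof}[Proof of Theorem \ref{thm:legendrian}]
Among the Legendrian knots whose push-off is transversely isotopic to $K_n$, choose one, $\lambda_n$, with maximal $\tb$. It exists by Bennequin's inequality. Suppose that $\lambda_n$ is a stabilization of $\lambda$. Then either $\lambda$ has the same push-off, which contradicts maximality, or $K_n$ is the stabilization of the push-off of $\lambda$, which contradicts Theorem \ref{thm:transverse}. So $\lambda_n$ is a peak. Let $g$ be the genus of $\mathcal K$. Adding $\tb-\rot=\slk(K_0)-2n$ to $\tb+\rot\leq2g-1$ gives
$$2\,\tb(\lambda_n)\leq \slk(K_0)+2g-1-2n .$$
Thus $\tb(\lambda_n)\to-\infty$.
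\end{proof}

\subsection{Closed Braids and Grid Diagrams}

\begin{proof}[Proof of Corollary \ref{cor:diagrams}]
Represent $K_n$ by a closed braid of smallest index $b_n$, and let $w_n$ be its exponent sum. Conjugations, exchange moves and positive Markov moves preserve the transverse type \cite{BW}. After any exchange moves, a positive destabilization would contradict the minimality of $b_n$, and a negative one would contradict the fact that $K_n$ is a peak. The Morton-Franks-Williams inequality \cite{Mt} bounds $w_n+b_n$ from below in terms of $\mathcal K$. Since $w_n-b_n=\slk(K_n)\to-\infty$, we get $b_n\to\infty$.

Similarly, represent $\lambda_n$ by a grid diagram of smallest size. Exchange moves preserve the Legendrian type, and a grid destabilization either preserves it or destabilizes it, see \cite{DP}. So no destabilization is possible after exchange moves. There are finitely many grid diagrams of each size, so the sizes are unbounded.
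\end{proof}

\section{Outlook: Further Questions}

Our knots meet a Heegaard torus in two points, and all the peaks come from twisting along that torus. This suggests what may remain of finiteness.

\begin{question}[Small knots]
Suppose that the exterior of a knot contains no essential surface with meridional boundary. Does the knot type have finitely many peaks?
\end{question}

\begin{question}[Finiteness up to twisting]
Are the peaks of an arbitrary knot type obtained from finitely many of them by twisting along tori that meet the knot transversely?
\end{question}

A positive answer would be the analogue for knots of the coarse classification in \cite{CGH}. One can also ask how far the obstruction of Lemma \ref{lem:peak} reaches.

\begin{question}[Detecting peaks via covers]
Does every transverse peak have a tight cover, of finite or infinite degree and with arbitrary local degrees, that branches non-trivially along it?
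\end{question}

\end{document}
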